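\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title{Minimal Null Control Time of an Undamped Stokes-Plate System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Stokes fluid in a periodic channel of dimension two or three, one wall of which is an elastic beam or plate without structural damping. The control is a force supported in an arbitrary open subset of the fluid. We first prove that the system is null controllable in time $T$ if and only if $T$ exceeds an explicit multiple of the distance from the control region to the elastic wall. The key step is an inequality of Ingham-M\"untz type that separates the fluid spectrum from the plate spectrum. We then show that, if the plate is replaced by a membrane, null controllability can fail in every time.
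\end{abstract}

\section*{Introduction}
\noindent
Let $d\in\{2,3\}$, $L,\nu,m,\alpha>0$ and $\sigma\geq0$. Let $\omega$ be a nonempty open subset of the channel $\Omega=\T^{d-1}\times(0,L)$, where $\T=\mathbb{R}/2\pi\mathbb{Z}$. We study the control system
\begin{subequations}\label{sys}
\begin{align}
&\partial_t u-\nu\Delta u+\nabla p=\mathbf{1}_\omega f,\qquad \operatorname{div}u=0, \label{sys1}\\
&m\,\partial_{tt}\eta+\alpha\Delta_x^2\eta-\sigma\Delta_x\eta=-p|_{y=0}, \label{sys2}\\
&u|_{y=0}=(0,\partial_t\eta),\qquad u|_{y=L}=0, \label{sys3}
\end{align}
\end{subequations}
for $t>0$ and $(x,y)\in\Omega$. The fluid velocity $u=(w,v)$ has horizontal part $w$ and vertical part $v$. The wall $y=0$ has vertical displacement $\eta(t,x)$, of zero mean. Only the pressure appears in \eqref{sys2}, because $\partial_yv=-\operatorname{div}_xw$ vanishes on the wall. System \eqref{sys} is the linearization at rest of a standard model for a viscous flow along an elastic wall, such as blood flow in a large vessel.

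Approximate controllability of related hydro-elastic models goes back to \cite{LionsZuazua,OssesPuel}. The null controllability results that we know of all modify the equation of the wall. In \cite{Lequeurre} it is truncated to finitely many modes. In \cite{BT1} it is replaced by a heat equation, as a first step towards the plate and wave equations. The closest results are those of Buffe and Takahashi \cite{BT2,BT3}. For $d=2$, with a structural damping $-\partial_{xx}\partial_t\eta$ added to \eqref{sys2}, they prove null controllability in every time, also locally for the nonlinear system, and with a single scalar control in \cite{BT3}. That damping makes the semigroup analytic. Without it the semigroup is only of Gevrey class \cite{BadraTakahashi}, and as far as we know null controllability has remained open.

We solve this problem in Section~\ref{sec:plate}. Set
\begin{equation}\label{gamma}
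\delta=\inf\{y\mid (x,y)\in\omega\},\qquad \beta=\sqrt{\frac{\alpha}{m}},\qquad
\gamma=\frac{\nu}{2m}\Big(1+\Re\sqrt{1+i\beta/\nu}\Big).
\end{equation}
We prove that \emph{\eqref{sys} is null controllable in time $T$ if and only if $T>\delta/\gamma$}. A horizontal force suffices, so one scalar control is enough when $d=2$. For shorter times we determine which spaces, in an exponentially weighted scale, consist of null controllable data (Theorem~\ref{thm:main}). Section~\ref{sec:membrane} treats the case $\alpha=0$, where the wall obeys a wave equation and null controllability can fail for every $T$ (Theorem~\ref{thm:membrane}).

Our approach comes from the work of Lhachemi, Prieur and Tr\'elat \cite{LPT} on a one-dimensional wave-heat cascade. They split the spectrum into a parabolic and a hyperbolic branch, bound both families of coefficients by the Ingham-M\"untz inequality of \cite{ZhangZuazua,KomornikTenenbaum}, and obtain a weighted controllability space from the observation of the eigenvectors. Related splittings appear in \cite{LebeauZuazua,BKLB}. The Ingham-M\"untz inequality itself does not apply to \eqref{sys}: the fluid eigenvalues are too dense for the M\"untz condition, and the plate eigenvalues leave every vertical strip. Proposition~\ref{prop:IM} provides a substitute.

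\section{Controllability of the Stokes-plate system}\label{sec:plate}
\noindent
Functions are complex-valued; for real data one takes the real part of the control. The measure of $\T^{d-1}$ is normalized to $1$, and $(\cdot,\cdot)$ is the inner product of $L^2(\Omega)$. The state $X=(u,\xi,\eta)$, where $\xi=\partial_t\eta$, belongs to the Hilbert space
\begin{multline*}
\cH=\Big\{(u,\xi,\eta)\in L^2(\Omega)^d\times L^2(\T^{d-1})\times H^2(\T^{d-1})\ \Big|\\
\operatorname{div}u=0,\ \ v|_{y=0}=\xi,\ \ v|_{y=L}=0,\ \ \textstyle\int\eta=0\Big\},
\end{multline*}
whose inner product $\langle\cdot,\cdot\rangle$ is given by
$$\|X\|^2=\|u\|^2+m\|\xi\|^2+\alpha\|\Delta_x\eta\|^2+\sigma\|\nabla_x\eta\|^2 .$$
This space is the orthogonal sum of the Fourier modes $\cH_j$, $j\in\mathbb{Z}^{d-1}$, whose elements depend on $x$ through the factor $e^{ij\cdot x}$. In $\cH_j$ we identify $\xi$ and $\eta$ with their coefficients, and we write
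$$k=|j|,\qquad \kappa_k=\alpha k^4+\sigma k^2 .$$
Let $\cV_j$ be the space of divergence-free fields $\varphi\in H^1(\Omega)^d$ of mode $j$ that vanish on $y=L$ and equal $(0,\xi(\varphi)e^{ij\cdot x})$ on $y=0$, for some $\xi(\varphi)\in\mathbb{C}$. In mode $j$, system \eqref{sys} means that $\dot\eta=\xi$ and
\begin{equation}\label{weak}
\frac{\mathrm{d}}{\mathrm{d}t}\Big((u,\varphi)+m\,\xi\,\overline{\xi(\varphi)}\Big)+\nu(\nabla u,\nabla\varphi)+\kappa_k\,\eta\,\overline{\xi(\varphi)}=(\mathbf{1}_\omega f,\varphi)
\quad\forall\varphi\in\cV_j .
\end{equation}
As explained in Appendix~\ref{app:wp}, this defines an operator $\cA_j$ with compact resolvent that generates an analytic semigroup of contractions, and
\begin{equation}\label{strip}
\operatorname{spec}\cA_j\subset\big\{\Re\lambda\leq0,\ |\Im\lambda|\leq\sqrt{\kappa_k/m}\big\}.
\end{equation}
The generator of \eqref{sys} is $\cA=\bigoplus_j\cA_j$. Its adjoint is $\cA^*=\cJ\cA\cJ$, where $\cJ(u,\xi,\eta)=(u,\xi,-\eta)$. We denote by $u_X=(w_X,v_X)$ the velocity of the free solution $e^{t\cA}X$.

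The letters $c,C$ denote positive constants that do not depend on the Fourier mode, the spectral parameter or the solution.

\subsection{Spectral properties of $\cA$}
\noindent
We first compute the response of the fluid to a motion of the wall. For $k\geq1$, define
$$\Lambda=\{\lambda\in\mathbb{C}\mid|\Im\lambda|\leq-\Re\lambda\},\qquad \Lambda_k=\Lambda-\frac{\nu k^2}{2},\qquad \Sigma_k=\overline{\mathbb{C}\setminus\Lambda_k}.$$
For $\lambda\in\Sigma_k$, let $q$ be the principal square root of $k^2+\lambda/\nu$. Then $|\arg q|\leq3\pi/8$, and $|q|^2$ is comparable to $k^2+|\lambda|$. In particular $\Re q\geq ck$. We set
$$a_\lambda(u,\varphi)=\lambda(u,\varphi)+\nu(\nabla u,\nabla\varphi),\qquad u[v]=e^{ij\cdot x}\Big(\frac{ij}{k^2}v'(y),\,v(y)\Big),$$
and consider the boundary value problem
\begin{equation}\label{bvp}
(\partial_y^2-k^2)(\partial_y^2-q^2)v=0,\qquad v(0)=1,\quad v'(0)=v(L)=v'(L)=0 .
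\end{equation}
It makes sense for every real $k\geq1$, as do the estimates below, which only involve integrals in $y$. Its counterpart on the half-line has the solution
$$v^\infty(y)=\frac{qe^{-ky}-ke^{-qy}}{q-k},$$
extended by continuity at $q=k$.

\begin{lemma}\label{lem:Z}
For $\lambda\in\Sigma_k$, problem \eqref{bvp} has a unique solution $v_\lambda$, holomorphic in $\lambda$. Set $u_\lambda=u[v_\lambda]$ and $Z_k(\lambda)=\nu k^{-2}v_\lambda'''(0)$. Then $\|u_\lambda\|\leq C$,
\begin{equation}\label{Zweak}
a_\lambda(u_\lambda,\varphi)=Z_k(\lambda)\,\overline{\xi(\varphi)}\qquad\forall\varphi\in\cV_j,
\end{equation}
and
\begin{equation}\label{Zapprox}
\|u_\lambda-u[v^\infty]\|+\frac{1}{|q|^2}\Big|Z_k(\lambda)-\frac{\nu q(q+k)}{k}\Big|\leq Ck^2e^{-L\min(k,\Re q)} .
\end{equation}
\end{lemma}

\begin{proof}
Put $\|u\|_q^2=|q|^2\|u\|^2+\|\nabla u\|^2$. Fields of mode $j$ satisfy $\|\nabla u\|\geq k\|u\|$, and $|\arg(\lambda+\nu k^2/2)|\leq3\pi/4$. Hence
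\begin{equation}\label{coercive}
|a_\lambda(u,u)|\geq c\|u\|_q^2,\qquad |a_\lambda(u,\varphi)|\leq C\|u\|_q\|\varphi\|_q .
\end{equation}
For $v,\chi\in H^2(0,L)$ we have $\|u[\chi]\|_q\leq C|q|\,\|\chi\|_{H^2}$ and
$$a_\lambda(u[v],u[\chi])=\frac{\nu}{k^2}\int_0^L\big(v''\bar\chi''+(k^2+q^2)v'\bar\chi'+k^2q^2v\bar\chi\big)\dd y .$$
The Lax-Milgram theorem in $H_0^2(0,L)$ gives existence, uniqueness and holomorphy. Integration by parts gives \eqref{Zweak} for $\varphi=u[\chi]\in\cV_j$. A general $\varphi\in\cV_j$ differs from such a field by a horizontal field orthogonal to $j$, which contributes to neither side.

Let $r$ be any solution of the differential equation in \eqref{bvp}. Let $\chi$ be the cubic polynomial with $r-\chi\in H_0^2(0,L)$. Since $a_\lambda(u[r],u[r-\chi])=0$, \eqref{coercive} gives
$$\|u[r]\|_q\leq C|q|\big(|r(0)|+|r'(0)|+|r(L)|+|r'(L)|\big).$$
Taking $r=v_\lambda$ yields $\|u_\lambda\|\leq C$.

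Now take $r=v_\lambda-v^\infty$. Then $r(0)=r'(0)=0$. Treating the cases $|q|\leq2k$ and $|q|>2k$ separately in the formula for $v^\infty$, we find $|r(L)|+|r'(L)|\leq Ck^2e^{-L\min(k,\Re q)}$. This bounds $\|u[r]\|_q$. Finally, $\nu k^{-2}r'''(0)=a_\lambda(u[r],u[\chi_0])$ for a fixed smooth $\chi_0$ equal to $1$ near $0$ and to $0$ near $L$, while $(v^\infty)'''(0)=kq(q+k)$. This proves \eqref{Zapprox}.
\end{proof}

The characteristic function of the coupled system is
$$D_k(\lambda)=m\lambda^2+\lambda Z_k(\lambda)+\kappa_k .$$

\begin{lemma}\label{lem:spec}
There exist $k_0\geq1$ and $z_1,z_2\in\mathbb{C}$, with $\Re z_1=-\gamma$, such that for every real $k\geq k_0$ the function $D_k$ has exactly two zeros in $\Sigma_k$:
\begin{equation}\label{asymp}
\lambda_k^+=i\beta k^2+z_1k+z_2+O(1/k),\qquad \lambda_k^-=\overline{\lambda_k^+}.
\end{equation}
If $|j|=k\geq k_0$, these are the only spectral values of $\cA_j$ in $\Sigma_k$. They are algebraically simple eigenvalues, with eigenvectors $\phi_j^\pm=(u_{\lambda_k^\pm},1,1/\lambda_k^\pm)$ satisfying $c\leq\|\phi_j^\pm\|\leq C$. Their Riesz projectors $P_j^\pm$ are bounded uniformly in $j$, and for every integer $l\geq0$,
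\begin{equation}\label{decay}
\big\|\cA_j^le^{t\cA_j}(I-P_j^+-P_j^-)\big\|\leq C_l\,t^{-l}e^{-\nu k^2t/4}\qquad\forall t>0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\lambda=k^2z$ and $\hat q=\sqrt{1+z/\nu}$, with $z\in\Sigma_1$. By \eqref{Zapprox},
\begin{equation}\label{Dscaled}
k^{-4}D_k(k^2z)=mz^2+\alpha+\frac{\nu}{k}\,z\hat q(\hat q+1)+\frac{\sigma}{k^2}+O\big((1+|z|)^2e^{-ck}\big).
\end{equation}
In particular this equals $mz^2+\alpha+O((1+|z|)^2/k)$. Fix two small disjoint discs in $\Sigma_1$, centered at $\pm i\beta$. For large $k$, Rouch\'e's theorem gives one simple zero in each disc, and $|D_k(\lambda)|\geq c|q|^4$ when $z\in\Sigma_1$ lies outside the open discs. The two zeros are conjugate, since $D_k(\bar\lambda)=\overline{D_k(\lambda)}$.

Without its last term, the right-hand side of \eqref{Dscaled} is analytic in $(z,1/k)$ near $(i\beta,0)$. That last term moves the zero by $O(e^{-ck})$. The implicit function theorem therefore gives \eqref{asymp}, with
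$$z_1=-\frac{\nu}{2m}q_0(q_0+1),\qquad q_0=\sqrt{1+i\beta/\nu}.$$
Since $\Re(q_0^2)=1$, we have $\Re z_1=-\gamma$.

We next solve $(\lambda-\cA_j)(u,\xi,\eta)=(u_1,\xi_1,\eta_1)$ for $\lambda\in\Sigma_k$. This equation means that $\xi=\lambda\eta-\eta_1$ and
$$a_\lambda(u,\varphi)+(m\lambda\xi+\kappa_k\eta)\overline{\xi(\varphi)}=(u_1,\varphi)+m\xi_1\overline{\xi(\varphi)}\qquad\forall\varphi\in\cV_j.$$
Write $u=\xi u_\lambda+u^\circ$, with $\xi(u^\circ)=0$. By \eqref{Zweak} and \eqref{coercive}, the test fields with $\xi(\varphi)=0$ determine $u^\circ$, and $\|u^\circ\|\leq C|q|^{-2}\|u_1\|$. It remains to test with $\varphi=u_{\bar\lambda}$. We have $a_\lambda(u^\circ,u_{\bar\lambda})=\overline{a_{\bar\lambda}(u_{\bar\lambda},u^\circ)}=0$, so that
$$(Z_k+m\lambda)\xi+\kappa_k\eta=h,\qquad\text{where } h=(u_1,u_{\bar\lambda})+m\xi_1.$$
Consequently
$$D_k\,\eta=h+(Z_k+m\lambda)\eta_1,\qquad D_k\,\xi=\lambda h-\kappa_k\eta_1 .$$
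Since $|Z_k|+|\lambda|+\sqrt{\kappa_k}\leq C|q|^2$, we obtain, whenever $D_k(\lambda)\neq0$,
$$\|(\lambda-\cA_j)^{-1}\|\leq C|q|^{-2}+C|q|^2|D_k(\lambda)|^{-1}.$$
At $\lambda_k^\pm$, the same computation shows that the kernel is spanned by $\phi_j^\pm$, and the last bound shows that the pole is simple. The bounds on $\|\phi_j^\pm\|$ follow from Lemma~\ref{lem:Z} and \eqref{asymp}.

On $\partial\Lambda_k$, and on the boundaries of the two discs dilated by $k^2$, the resolvent is bounded by $C/(k^2+|\lambda|)$. Integrating over the circles bounds $P_j^\pm$. Moreover,
$$\cA_j^le^{t\cA_j}(I-P_j^+-P_j^-)=\frac1{2\pi i}\int_{\partial\Lambda_k}\lambda^le^{t\lambda}(\lambda-\cA_j)^{-1}\dd\lambda .$$
On this contour, $\Re\lambda\leq-\max(\nu k^2/2,|\lambda|/\sqrt2)$. This gives \eqref{decay} if $l\geq1$ or $k^2t\geq1$. The remaining case follows from $\|e^{t\cA_j}\|\leq1$.
\end{proof}

For integers $n\geq k_0^2$, set $\mu_n^\pm=\lambda^\pm_{\sqrt n}$ and $\mu_n=\mu_n^+$. By \eqref{asymp}, after increasing $k_0$,
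\begin{equation}\label{mu}
\begin{gathered}
\mu_n=i\beta n+z_1\sqrt n+O(1),\qquad \Im(\mu_{n+1}-\mu_n)\geq\beta/2,\\
\Re\mu_n<0<\Im\mu_n,\qquad \mu_n\notin\Lambda .
\end{gathered}
\end{equation}
Fix an integer $n_1\geq k_0^2$ such that $\Im\mu_{n_1}>\sqrt{\kappa_{k_0}/m}$. Using \eqref{strip} for $|j|<k_0$, and Lemma~\ref{lem:spec} with \eqref{mu} for $|j|\geq k_0$, we see that
\begin{equation}\label{disjoint}
\mu_n^\pm\notin\operatorname{spec}\cA_j\qquad\text{whenever } |j|^2<n_1\leq n .
\end{equation}
Let $\cN=\{|j|^2\mid j\in\mathbb{Z}^{d-1},\ |j|^2\geq n_1\}$, and define
$$\Pi_n^\pm=\bigoplus_{|j|^2=n}P_j^\pm\quad(n\in\cN),\qquad \Pi^{\mathrm p}=I-\sum_{n\in\cN}(\Pi_n^++\Pi_n^-),\qquad \cH^{\mathrm p}=\Pi^{\mathrm p}\cH .$$
These projectors are uniformly bounded, because the Fourier modes are orthogonal. They commute with the semigroup.

\begin{remark}
We call $\{\mu_n^\pm\mid n\in\cN\}$ the \emph{plate spectrum} and $\cH^{\mathrm p}$ the \emph{parabolic subspace}. The latter contains the finitely many modes $\cH_j$ with $|j|^2<n_1$. The plate eigenvectors oscillate with frequency close to $\beta k^2$, and the fluid damps them at a rate close to $\gamma k$.
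\end{remark}

\subsection{Observability of each branch}
\noindent
We use three known inequalities. Let $O\subset\T^{d-1}$ be a nonempty open set, and let $I\subset(0,L)$ be a nonempty open interval.
\begin{itemize}
\item There is $C$ such that every eigenfunction $g$ of $\Delta_x$ satisfies
\begin{equation}\label{zygmund}
\|g\|_{L^2(\T^{d-1})}\leq C\|g\|_{L^2(O)}.
\end{equation}
On $\T^2$ this is due to Zygmund \cite{Zygmund}; it also follows from \cite{Jaffard}. The case of $\T$ is a special case.
\item There is $C$ such that every trigonometric polynomial $g$ with frequencies $|j|\leq K$ satisfies (see \cite{JerisonLebeau})
\begin{equation}\label{spectral}
\|g\|_{L^2(\T^{d-1})}\leq Ce^{CK}\|g\|_{L^2(O)}.
\end{equation}
\item There is $C$ such that, for $0<\tau\leq1$ and $k\geq0$, every solution of $\partial_tz-\nu(\partial_y^2-k^2)z=g$ on $(0,L)$ with homogeneous Dirichlet conditions satisfies
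\begin{equation}\label{heat}
\|z(\tau)\|_{L^2(0,L)}\leq Ce^{C/\tau}\big(\|z\|_{L^2((0,\tau)\times I)}+\|g\|_{L^2((0,\tau)\times(0,L))}\big).
\end{equation}
For $k=0$ and $g=0$, see \cite{FCZ}. The general case follows by conjugation with $e^{-\nu k^2t}$ and Duhamel's formula.
\end{itemize}

\begin{lemma}\label{lem:plateobs}
The velocity $u$ of $\phi_j^\pm$ satisfies
\begin{equation}\label{upper}
\|u\|_{L^2(\omega)}\leq Ck^{-1/2}e^{-\delta k}.
\end{equation}
Conversely, for every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $n\in\cN$ and $X\in\Pi_n^\pm\cH$, the horizontal velocity $w$ of $X$ satisfies
\begin{equation}\label{lower}
\|X\|\leq C_\varepsilon e^{(\delta+\varepsilon)\sqrt n}\|w\|_{L^2(\omega)} .
\end{equation}
\end{lemma}

\begin{proof}
By conjugation it suffices to treat the sign $+$. At $\lambda=\lambda_k^+$ we have $q/k\to q_0$, and $\Re q_0>1$. For large $k$, the right-hand side of \eqref{Zapprox} is thus $Ck^2e^{-Lk}$, and $|v^\infty|+|(v^\infty)'|/k\leq Ce^{-ky}$. Since $\delta<L$, integration over $y>\delta$ gives \eqref{upper}.

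Choose a box $O\times I\subset\omega$, with $I=(y_1,y_2)$ and $0<y_1<y_2<\min(L,\delta+\varepsilon)$. We have
$$\frac{(v^\infty)'(y)}{k}=-\frac{q}{q-k}\big(e^{-ky}-e^{-qy}\big).$$
Hence \eqref{Zapprox} gives $\|v_\lambda'\|_{L^2(I)}\geq cke^{-ky_2}$ for large $k$. After decreasing $c$, this also holds for the finitely many remaining $k=\sqrt n$, $n\in\cN$, because $v_\lambda$ is analytic and nonconstant.

If $X=\sum_{|j|^2=n}c_j\phi_j^+$, then $w=k^{-2}v_\lambda'(y)\nabla_x\xi(x)$ with $\xi=\sum c_je^{ij\cdot x}$, and $\|X\|\leq C\|\xi\|$. Applying \eqref{zygmund} to the components of $\nabla_x\xi$ gives $\|\nabla_x\xi\|_{L^2(O)}\geq ck\|\xi\|$. This proves \eqref{lower}.
\end{proof}

On the parabolic subspace we apply the Lebeau-Robbiano method in the horizontal variables, as is done in \cite{BBGO,BT3}. We use its telescoping form, due to Miller \cite{Miller}.

\begin{lemma}\label{lem:parobs}
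For every $T>0$ there is $C_T$ such that
$$\|e^{T\cA}X\|\leq C_T\|w_X\|_{L^2((0,T)\times\omega)}\qquad\forall X\in\cH^{\mathrm p}.$$
\end{lemma}

\begin{proof}
Fix a box $O\times I\subset\omega$ and let $0<\tau\leq1$. In this proof, $C$ does not depend on $\tau$. Write $X(t)=e^{t\cA}X$ and $w=w_X$, and denote Fourier coefficients by the index $j$. Each $X_j(t)$ is smooth for $t>0$. We first claim that
\begin{equation}\label{onemode}
\|X_j(\tau)\|\leq Ce^{C(k+1/\tau)}\|w_j\|_{H^2(\tau/2,\tau;L^2(I))}.
\end{equation}
The function $w_j$ vanishes at $y=0$ and $y=L$, and it solves
$$\partial_tw_j-\nu(\partial_y^2-k^2)w_j=-ij\,p_j .$$
If $j=0$, then $v_0=\xi_0=\eta_0=0$, and \eqref{onemode} follows from \eqref{heat}.

Let $j\neq0$. The pressure is harmonic, so $\partial_y^2p_j=k^2p_j$. Fix $y'<y''$ in $I$, and an even smooth $\chi\geq0$ of integral $1$ whose translates by $y'$ and $y''$ are supported in $I$. Then
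$$\int p_j(t,y)\chi(y-y')\dd y=p_j(t,y')\int\chi(s)\cosh(ks)\dd s ,$$
and the last integral is at least $1$. The same holds at $y''$. Testing the equation of $w_j$ with the two translates therefore bounds $p_j(t,y')$ and $p_j(t,y'')$. These values determine $p_j$ through
$$p_j(t,y)=\frac{p_j(t,y')\sinh k(y''-y)+p_j(t,y'')\sinh k(y-y')}{\sinh k(y''-y')}.$$
We deduce that
\begin{equation}\label{pressure}
\|p_j(t)\|_{L^\infty(0,L)}\leq Ce^{Ck}\big(\|w_j(t)\|_{L^2(I)}+\|\partial_tw_j(t)\|_{L^2(I)}\big).
\end{equation}
The same estimate holds for the time derivative of the solution.

Now apply \eqref{heat} to $w_j$ and to $\partial_tw_j$ on $(\tau/2,\tau)$. It bounds $w_j(\tau)$ and $\partial_tw_j(\tau)$ in $L^2(0,L)$ by the right-hand side of \eqref{onemode}. The other components are recovered from \eqref{pressure} and
$$v_j(t,y)=\int_y^Lij\cdot w_j(t,s)\dd s,\qquad \xi_j=v_j|_{y=0},\qquad \kappa_k\eta_j=-m\dot\xi_j-p_j|_{y=0}.$$
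This proves \eqref{onemode}.

By \eqref{decay} and analyticity on the finitely many low modes, $\|\partial_t^lX(t)\|\leq C_lt^{-l}\|X\|$ for $0<t\leq1$. Set $E=\|w\|_{L^2((0,\tau)\times\omega)}$. Interpolation between $L^2$ and $H^4$ in time gives
$$\|w\|_{H^2(\tau/2,\tau;L^2(\omega))}\leq C\tau^{-2}E^{1/2}\|X\|^{1/2}.$$
Let $K\geq\sqrt{n_1}$. On $[\tau/2,\tau]$, the part of $X(t)$ with frequencies $|j|>K$ and its first two time derivatives are bounded by $C\tau^{-2}e^{-\nu K^2\tau/8}\|X\|$, by \eqref{decay}. Summing the squares of \eqref{onemode} over $|j|\leq K$ and using \eqref{spectral}, we obtain
$$\|X(\tau)\|\leq Ce^{C(K+1/\tau)}\Big(E^{1/2}\|X\|^{1/2}+e^{-\nu K^2\tau/8}\|X\|\Big).$$
Take $K=K_0/\tau$ with $K_0$ large, and apply Young's inequality. This gives $C_1>0$ such that
$$\|X(\tau)\|^2\leq e^{C_1/\tau}E^2+e^{-1/\tau}\|X\|^2\qquad\forall\tau\in(0,1],\ \forall X\in\cH^{\mathrm p}.$$

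Since the semigroup is contractive, we may assume $T\leq1$. Put $\vartheta=C_1/(C_1+1)$, $t_l=\vartheta^lT$ and $\tau_l=t_l-t_{l+1}$. The last inequality, applied to $X(t_{l+1})$, reads
$$e^{-C_1/\tau_l}\|X(t_l)\|^2-e^{-C_1/\tau_{l+1}}\|X(t_{l+1})\|^2\leq\int_{t_{l+1}}^{t_l}\!\int_\omega|w|^2 .$$
Summing over $l\geq0$ proves the lemma.
\end{proof}

\subsection{An inequality of Ingham-M\"untz type}
\noindent
We now show that the two branches can be distinguished in an arbitrarily short time. A convolution in time, constructed in Appendix~\ref{app:G}, removes the plate spectrum. On the parabolic subspace it can be inverted at the price of a short delay.

\begin{proposition}\label{prop:IM}
For all $T>0$ and $\varepsilon>0$ there is $C$ such that, for every $X\in\cH$,
\begin{equation}\label{IM}
\|e^{\varepsilon\cA}\Pi^{\mathrm p}X\|^2+\sum_{n\in\cN,\,\pm}e^{-2(\delta+\varepsilon)\sqrt n}\|\Pi_n^\pm X\|^2\leq C\int_0^T\!\!\int_\omega|w_X|^2 .
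\end{equation}
\end{proposition}

\begin{proof}
By density we may assume that $X$ has finitely many Fourier modes. Set $E=\|w_X\|_{L^2((0,T)\times\omega)}$. Fix $\tau>0$ such that
$$4\tau\leq T,\qquad 3\tau\leq\varepsilon,\qquad (2+3\gamma)\tau<\varepsilon.$$
Let $G$ be given by Lemma~\ref{lem:G} for this $\tau$. By the Paley-Wiener theorem, $G(\lambda)=\int_0^\tau g(s)e^{\lambda s}\dd s$ for some $g\in L^2(0,\tau)$. Put $G(\cA)=\int_0^\tau g(s)e^{s\cA}\dd s$.

Every $n\in\cN$ is a sum of two squares, so $G$ vanishes on the plate spectrum. Hence $G(\cA)X=G(\cA)\Pi^{\mathrm p}X$ belongs to $\cH^{\mathrm p}$. The solution issued from this state has horizontal velocity $\int_0^\tau g(s)w_X(t+s)\dd s$. Lemma~\ref{lem:parobs} gives
\begin{equation}\label{filtered}
\|e^{\tau\cA}G(\cA)\Pi^{\mathrm p}X\|\leq CE .
\end{equation}

Let $\psi(\lambda)=e^{2\tau\lambda}/G(\lambda)$. By Lemma~\ref{lem:G}(c), $\psi$ is holomorphic near $\Lambda$, and $|\psi(\lambda)|\leq Ce^{-(\sqrt2-1)\tau|\lambda|}$ on $\Lambda$. For $|j|^2\geq n_1$, define on $\cH^{\mathrm p}\cap\cH_j$ the operator
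$$\Psi_j=\frac1{2\pi i}\int_{\partial\Lambda_k}\psi(\lambda)(\lambda-\cA_j)^{-1}\dd\lambda .$$
These operators are uniformly bounded, by the resolvent estimate in the proof of Lemma~\ref{lem:spec}.

For each of the finitely many $j$ with $|j|^2<n_1$, the function $G$ has no zero on $\operatorname{spec}\cA_j$, by \eqref{disjoint} and Lemma~\ref{lem:G}(c). We define $\Psi_j$ by the same integral over another contour. It consists of $\partial(\Lambda-a)$, with $a>0$ chosen to avoid the spectrum, and of small circles around the eigenvalues outside $\Lambda-a$. There are finitely many of those, by \eqref{strip}.

The operator $\Psi=\bigoplus_j\Psi_j$ is bounded on $\cH^{\mathrm p}$. The holomorphic functional calculus gives $\Psi G(\cA)=e^{2\tau\cA}$ on that space. Thus \eqref{filtered} implies
\begin{equation}\label{parpart}
\|e^{3\tau\cA}\Pi^{\mathrm p}X\|\leq CE ,
\end{equation}
which bounds the first term of \eqref{IM}.

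Let $w_n^\pm\in L^2(\omega)^{d-1}$ be the horizontal velocity of $\Pi_n^\pm X$, restricted to $\omega$. By \eqref{parpart}, we can subtract the parabolic part from $w_X$ on $(3\tau,4\tau)$ and get
\begin{equation}\label{platepart}
\int_0^\tau\Big\|\sum_{n\in\cN,\,\pm}e^{\mu_n^\pm(3\tau+s)}w_n^\pm\Big\|_{L^2(\omega)}^2\dd s\leq CE^2 .
\end{equation}
By the Paley-Wiener theorem, there are $g_n^\pm\in L^2(0,\tau)$ such that
$$\int_0^\tau g_n^\pm(s)e^{\lambda s}\dd s=\frac{G(\lambda)}{(\lambda-\mu_n^\pm)\,G'(\mu_n^\pm)} .$$
This function equals $1$ at $\mu_n^\pm$ and vanishes on the rest of the plate spectrum. Since $|\Re\mu_n|\geq c$, Plancherel's theorem and Lemma~\ref{lem:G}(a),(b) give $\|g_n^\pm\|_{L^2}\leq Ce^{\tau\sqrt n}$.

Integrating the sum in \eqref{platepart} against $g_n^\pm$ yields $\|w_n^\pm\|\leq Ce^{(1+3\gamma)\tau\sqrt n}E$. Then \eqref{lower}, with $\tau$ in place of $\varepsilon$, gives
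$$\|\Pi_n^\pm X\|\leq Ce^{(\delta+(2+3\gamma)\tau)\sqrt n}E .$$
Since $(2+3\gamma)\tau<\varepsilon$, the series in \eqref{IM} is bounded by $CE^2$.
\end{proof}

\subsection{Controllability}
\noindent
The weights in \eqref{IM} lead to the following Hilbert spaces. For $r\geq0$, let $V_r$ be the set of $X\in\cH$ such that
$$\|X\|_{V_r}^2=\|X\|^2+\sum_{n\in\cN,\,\pm}e^{2r\sqrt n}\|\Pi_n^\pm X\|^2<+\infty .$$
We have $V_0=\cH$, with equivalent norms. We say that \eqref{sys} is \emph{null controllable in $V_r$ in time $T$} if every $X_0\in V_r$ is steered to $X(T)=0$ by some $f\in L^2((0,T)\times\omega)^d$. A control is \emph{horizontal} if its last component vanishes.

\begin{theorem}\label{thm:main}
Let $\omega\subset\Omega$ be nonempty and open, let $\delta$ and $\gamma$ be given by \eqref{gamma}, and let $T>0$.
\begin{enumerate}
\item System \eqref{sys} is null controllable in $\cH$ in time $T$ if and only if $T>\delta/\gamma$.
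\item More generally, for $r\geq0$, it is null controllable in $V_r$ in time $T$ if and only if $r+\gamma T>\delta$. In that case horizontal controls suffice.
\item It is approximately controllable in $\cH$ in time $T$ by horizontal controls, whatever the value of $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\cA^*=\cJ\cA\cJ$, the controlled solution satisfies
\begin{equation}\label{duality}
\langle X(T),\cJ Y\rangle=\langle e^{T\cA}X_0,\cJ Y\rangle+\int_0^T\!\!\int_\omega f(t)\cdot\overline{u_Y(T-t)}\qquad\forall Y\in\cH .
\end{equation}
For the same reason, $(\Pi_n^\pm)^*=\cJ\Pi_n^\mp\cJ$ and $(\Pi^{\mathrm p})^*=\cJ\Pi^{\mathrm p}\cJ$. Hence
$$\langle e^{T\cA}X_0,\cJ Y\rangle=\langle X_0,\cJ e^{T\cA}\Pi^{\mathrm p}Y\rangle+\sum_{n\in\cN,\,\pm}e^{\mu_n^\pm T}\langle\Pi_n^\pm X_0,\cJ\Pi_n^\mp Y\rangle .$$

Assume that $r+\gamma T>\delta$. We have $|e^{\mu_n^\pm T}|\leq Ce^{-\gamma T\sqrt n}$. The Cauchy-Schwarz inequality and \eqref{IM}, with $\varepsilon=\min(T,r+\gamma T-\delta)$, give
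$$|\langle e^{T\cA}X_0,\cJ Y\rangle|\leq C\|X_0\|_{V_r}\|w_Y\|_{L^2((0,T)\times\omega)} .$$
The Riesz representation theorem then provides a horizontal $f$ for which the right-hand side of \eqref{duality} vanishes for all $Y$. Thus $X(T)=0$.

Conversely, assume null controllability in $V_r$. By \eqref{duality} and the uniform boundedness principle,
\begin{equation}\label{necessary}
|\langle e^{T\cA}X_0,\cJ Y\rangle|\leq C\|X_0\|_{V_r}\|u_Y\|_{L^2((0,T)\times\omega)}\qquad\forall X_0\in V_r,\ \forall Y\in\cH.
\end{equation}
Take $Y=\phi_j^+$ and $X_0=\cJ Y$. The left-hand side equals $e^{T\Re\lambda_k^+}\|Y\|^2$, which is at least $ce^{-\gamma Tk}$. Since $X_0\in\cH_j$, we have $\|X_0\|_{V_r}\leq Ce^{rk}$. With \eqref{upper}, we obtain
$$k^{1/2}\leq Ce^{(r+\gamma T-\delta)k}$$
for all large integers $k$. This forces $r+\gamma T>\delta$. Item 2 is proved, and Item 1 is the case $r=0$.

Finally, suppose that $w_Y=0$ on $(0,T)\times\omega$. By \eqref{IM}, all $\Pi_n^\pm Y$ vanish and $e^{\varepsilon\cA}\Pi^{\mathrm p}Y=0$ for every $\varepsilon>0$. Hence $Y=0$. By \eqref{duality}, the states reachable by horizontal controls are dense, which is Item 3.
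\end{proof}

\begin{remark}
The minimal time depends on $\omega$ only through its distance to the elastic wall, and it does not depend on $L$ or $\sigma$. It balances two exponentials: a vibration of wave number $k$ is seen from $\omega$ with amplitude about $e^{-\delta k}$, and it decays like $e^{-\gamma kt}$. A structural damping gives a decay rate of order $k^2$ instead, which explains why no minimal time appears in \cite{BT2,BT3}.
\end{remark}

\begin{remark}
The space $V_r$ contains every state such that $\sum_je^{2r|j|}\|X_j\|^2<+\infty$. Thus states that are analytic in $x$ with radius larger than $\delta$ are null controllable in every positive time.
\end{remark}

\section{The case of a membrane}\label{sec:membrane}
\noindent
We now take $\alpha=0$ and $\sigma>0$, so that \eqref{sys2} is a wave equation. The space $\cH$ and the operator $\cA$ are defined as before, with $\eta\in H^1(\T^{d-1})$. Let $\ell$ be a root with largest real part of
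$$m\ell^2+2\nu\ell+\sigma=0 .$$
Then $\Re\ell<0$, and $\ell$ is real if and only if $m\sigma\leq\nu^2$. The wall now has eigenvalues close to $\ell k$, which for real $\ell$ resemble those of the half-heat equation. Koenig \cite{Koenig} showed by complex analysis that such a spectrum obstructs null controllability. We adapt his idea, using an explicit series of Mittag-Leffler type.

\begin{theorem}\label{thm:membrane}
Let $\alpha=0$, $\sigma>0$ and $T>0$. Assume that $\omega$ does not meet the slab $\{x_1\in J\}$, for some arc $J\subset\T$ of length greater than $T|\Im\ell|$. Then \eqref{sys} is not null controllable in $\cH$ in time $T$.

In particular, if $m\sigma\leq\nu^2$ and $\omega$ misses such a slab of positive width, then \eqref{sys} is not null controllable in any time.
\end{theorem}

\begin{proof}
As in \eqref{necessary}, null controllability would imply
\begin{equation}\label{obsmem}
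\|e^{T\cA}Y\|\leq C\|u_Y\|_{L^2((0,T)\times\omega)}\qquad\forall Y\in\cH .
\end{equation}
After a translation in $x_1$, there is $\varepsilon>0$ with the following property. For $(x,y)\in\omega$ and $t\in[0,T]$, the number $x_1+t\Im\ell$ is congruent modulo $2\pi$ to some $\varphi\in[\pi\varepsilon,2\pi-\pi\varepsilon]$. Put $\vartheta=e^{-T|\Re\ell|/\varepsilon}$, and choose $\theta\in(0,\pi/2)$ with $\cos\theta<\vartheta$. For a large $k_*\in\frac12+\mathbb{N}$, let
$$S=\{k\in\mathbb{C}\mid|\arg k|\leq\theta,\ |k|\geq k_*\}.$$

We first extend the eigenelements to $k\in S$. Let $\lambda=kz$, with $z$ in a small closed disc centered at $\ell$ that does not contain $0$, and let
$$q=k\sqrt{1+z/(\nu k)}=k+\frac{z}{2\nu}+O(1/|k|).$$
We solve \eqref{bvp} in the basis $e^{-ky}$, $e^{-qy}$, $e^{-k(L-y)}$, $e^{-q(L-y)}$. The boundary conditions form a $4\times4$ system. Its two diagonal $2\times2$ blocks have determinants $\pm(q-k)$ and inverses of size $O(|k|)$. Its other entries are $O(|k|e^{-L\Re k})$. For $k_*$ large there is thus a unique solution $v$, holomorphic in $(k,z)$. Its coefficients differ from those of $v^\infty$ by $O(|k|^3e^{-L\Re k})$. It follows that $Z_k(kz)=2\nu k+3z/2+O(1/|k|)$, and
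$$k^{-2}D_k(kz)=mz^2+2\nu z+\sigma+\frac{3z^2}{2k}+O(|k|^{-2}).$$
If $\ell$ is a simple root, Rouch\'e's theorem gives a unique zero $z=\ell+O(1/|k|)$. If $\ell$ is a double root, we put $z=\ell+k^{-1/2}z'$ and apply that theorem near one of the two simple roots of $mz'^2+3\ell^2/2$. In both cases we obtain a zero
$$\lambda(k)=\ell k+O(|k|^{1/2})$$
of $D_k$, holomorphic on $S$.

Let $U(k,y)$ be the vector with first component $iv'(y)/k$, last component $v(y)$, and middle component $0$ if $d=3$. It is holomorphic and polynomially bounded on $S$, uniformly in $y$. For integers $k>k_*$, the state $\phi_k=e^{ikx_1}(U(k,\cdot),1,1/\lambda(k))$ is an eigenvector of $\cA$ for $\lambda(k)$. Its norm is at least $\sqrt m$ and grows at most polynomially.

For $K\geq1$, define
$$b_K(k)=\exp\big(\varepsilon k(1-\log(k/K))\big),\qquad Y_K=\sum_{k>k_*}b_K(k)\phi_k\in\cH .$$
The function $b_K$ decays faster than any exponential in $S$. For $(x,y)\in\omega$ and $t\in[0,T]$, the residue theorem gives
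$$u_{Y_K}(t,x,y)=\int_{\partial S}b_K(k)\,e^{(\lambda(k)-ik\Im\ell)t}\,U(k,y)\,\frac{e^{ik\varphi}}{e^{2\pi ik}-1}\dd k .$$
On the rays $k=se^{\pm i\theta}$, the last factor is bounded by $Ce^{-\pi\varepsilon s\sin\theta}$. The product of the two middle factors is bounded by $Ce^{C\sqrt s}$. Since $s(1-\log(s/K))\leq K$, we also have
$$|b_K(k)|\leq\exp\Big(\varepsilon K\cos\theta+\frac\pi2\varepsilon s\sin\theta\Big).$$
The arc $|k|=k_*$ contributes $O(K^{\varepsilon k_*})$. Therefore
$$\|u_{Y_K}\|_{L^2((0,T)\times\omega)}\leq Ce^{\varepsilon K\cos\theta}.$$
On the other hand, the $\phi_k$ are orthogonal. Keeping only $k=\lfloor\vartheta K\rfloor$, for which $-\varepsilon\log(k/K)\geq T|\Re\ell|$, we get
$$\|e^{T\cA}Y_K\|\geq c\,e^{\varepsilon\vartheta K-C\sqrt K}.$$
Since $\cos\theta<\vartheta$, this contradicts \eqref{obsmem} as $K\to+\infty$.
\end{proof}

\section{Conclusion}
\noindent
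We have determined exactly the times in which the undamped Stokes-plate system \eqref{sys} is null controllable from an arbitrary open subset of the fluid, including the critical time. Structural damping is not needed for null controllability. Without it, however, a waiting time appears as soon as the control region is at positive distance from the wall. Theorem~\ref{thm:membrane} shows that the bending stiffness cannot in general be removed as well.

Several questions are not settled here. Our results are linear, and the usual passage to the Navier-Stokes equations relies on controllability in arbitrarily small time, which fails when $\delta>0$. The proof uses a flat wall and, for $d=3$, the arithmetic of the square torus. Finally, Theorem~\ref{thm:membrane} is only an obstruction. In particular it leaves open large times for a membrane with $m\sigma>\nu^2$.

\appendix
\section{Appendix}
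\subsection{The semigroup and its adjoint}\label{app:wp}
\noindent
Let $j\neq0$, and let $\mathsf H_j$ be the space of the first two components $(u,\xi)$ of elements of $\cH_j$, with squared norm $\|u\|^2+m|\xi|^2$. Its elements are given by $u=u[v]+u^\perp$ and $\xi=v(0)$. Here $v\in H^1(0,L)$ satisfies $v(L)=0$, and $u^\perp$ is a horizontal $L^2$ field orthogonal to $j$, absent if $d=2$. Such a field lies in $\cV_j$ exactly when $v'\in H_0^1(0,L)$ and $u^\perp\in H_0^1$. Hence $\cV_j$ embeds densely and compactly in $\mathsf H_j$. The form $\nu(\nabla u,\nabla\varphi)$ thus defines a positive self-adjoint operator $\mathsf A_j$ on $\mathsf H_j$ with compact resolvent.

Let $\mathsf T(u,\xi)=\xi$, so that $\|\mathsf T\|\leq m^{-1/2}$. Equation \eqref{weak} corresponds to
$$\cA_j=\begin{pmatrix}-\mathsf A_j&0\\0&0\end{pmatrix}+\begin{pmatrix}0&-\kappa_k\mathsf T^*\\ \mathsf T&0\end{pmatrix}\qquad\text{on }\cH_j=\mathsf H_j\times\mathbb{C}.$$
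The first term is self-adjoint and nonpositive. The second is skew-adjoint for the energy norm, with norm at most $\sqrt{\kappa_k/m}$. This gives the analytic contraction semigroup, the inclusion \eqref{strip}, and $\cA_j^*=\cJ\cA_j\cJ$. For $j=0$ we have $v=\xi=\eta=0$, and $\cA_0$ is the Dirichlet operator $\nu\partial_y^2$ acting on $w$.

The orthogonal sum $\cA$ therefore generates a contraction semigroup on $\cH$. The control operator is bounded, with adjoint $X\mapsto u|_\omega$.

\subsection{An entire function vanishing on the plate spectrum}\label{app:G}
\noindent
The construction is a canonical product corrected by a multiplier, as is classical in the moment method. Its exponential type can be made small because sums of two squares have density zero. Sparsity of this kind was used for Schr\"odinger and plate equations in \cite{RTTT}.

\begin{lemma}\label{lem:G}
Let $(\mu_n)_{n\geq n_1}$ satisfy \eqref{mu}, with $\Re z_1<0$. For every $\tau>0$ there are an entire function $G$, with $G(\bar\lambda)=\overline{G(\lambda)}$, and constants $c,C>0$ such that:
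\begin{enumerate}
\item[(a)] $|G(\lambda)|\leq C(1+|\lambda|)^{-1}e^{\tau\max(\Re\lambda,0)}$ for all $\lambda\in\mathbb{C}$;
\item[(b)] $G(\mu_n)=0$ and $|G'(\mu_n)|\geq ce^{-\tau\sqrt n}$ whenever $n\geq n_1$ is a sum of two squares;
\item[(c)] every zero of $G$ with $\Re\lambda\leq0$ is one of the $\mu_n$ or $\bar\mu_n$ with $n\geq n_1$, and $|G(\lambda)|\geq ce^{-\tau|\lambda|}$ on $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a periodic set of indices.} If a prime $p\equiv3\pmod4$ divides a sum of two squares, then so does $p^2$. Given a finite set $\mathcal P$ of such primes, let $\mathcal S$ be the set of $n\geq n_1$ such that $p\mid n$ implies $p^2\mid n$ for all $p\in\mathcal P$. This set is periodic and contains all sums of two squares that are at least $n_1$. Its density is
$$\rho=\prod_{p\in\mathcal P}\big(1-p^{-1}+p^{-2}\big).$$
The sum of $1/p$ over the primes $p\equiv3\pmod 4$ diverges, so $\rho$ can be made arbitrarily small. Define
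$$F(\lambda)=\prod_{n\in\mathcal S}\big(1-\lambda^2/\mu_n^2\big).$$
Below, $C$ may depend on $\mathcal P$, but $C_0$ and $C_1$ do not.

\smallskip
\emph{Step 2: the size of $F$ away from its zeros.} Let $\zeta(s)=i\beta s+z_1\sqrt s$ and $R=1+2\sup_n|\mu_n-\zeta(n)|$. Fix $s_0\geq n_1$ so large that $|\zeta'(s)-i\beta|\leq\beta/2$ and $\Im\zeta(s)\geq\beta s/2\geq R$ for $s\geq s_0$. The curve $\Gamma=\zeta([s_0,+\infty))$ is a $1$-Lipschitz graph over part of the imaginary axis. Call $\lambda$ \emph{admissible} if $|\lambda|$ is large and $\operatorname{dist}(\pm\lambda,\Gamma)\geq R$. We claim that admissible points satisfy
\begin{equation}\label{logF}
\big|\log|F(\lambda)|\big|\leq C_0\rho\big(|\Re\lambda|+\sqrt{|\lambda|}\big)+C\log|\lambda| .
\end{equation}

Let $\Phi(s)=\log(1-\lambda^2/\zeta(s)^2)$, with the continuous branch that vanishes at infinity. Since $\Im\zeta$ is increasing, the argument of $\zeta(s)-a$ varies by at most $2\pi$ for any $a\notin\Gamma$. Hence $|\Im\Phi|\leq8\pi$. There are also $s_\pm\geq s_0$ such that
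$$|\zeta(s)\pm\lambda|\geq\max\big(R,\beta|s-s_\pm|/2\big).$$
For $s\leq4|\lambda|/\beta$, it follows that
$$|\Phi'(s)|\leq C_0\sum_{s_*}\frac1{1+|s-s_*|},\qquad |\Phi(s)|\leq C_0+C_0\sum_{s_*}\log^+\frac{|\lambda|}{|s-s_*|},$$
where $s_*$ runs over $\{0,s_+,s_-\}$. For larger $s$ we have $|\Phi(s)|+s|\Phi'(s)|\leq C_0|\lambda|^2/s^2$. Therefore
\begin{equation}\label{Phi}
\int_{s_0}^\infty|\Phi'(s)|\dd s\leq C_0\log|\lambda|,\qquad \int_{s_0}^\infty|\Phi(s)|\frac{\mathrm{d}s}{\sqrt s}\leq C_0\sqrt{|\lambda|}.
\end{equation}

The bounds on $\Phi'(n)$ also hold for the derivative of $z\mapsto\log(1-\lambda^2/z^2)$ on the segment $[\zeta(n),\mu_n]$. Replacing $\mu_n$ by $\zeta(n)$ and dropping the factors with $n\leq s_0$ thus changes $\log|F(\lambda)|$ by $O(\log|\lambda|)$. The counting function of $\mathcal S$ is $\rho s+O(1)$. Summation by parts and \eqref{Phi} then give
$$\log|F(\lambda)|=\rho\,\Re\int_{s_0}^\infty\Phi(s)\dd s+O(\log|\lambda|).$$
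In this integral we insert the identity $1=\big(\zeta'(s)-z_1/(2\sqrt s)\big)/(i\beta)$. The second resulting term is controlled by \eqref{Phi}. For the first one, $\Phi\zeta'$ has the primitive
$$\zeta\,\Phi+\lambda\log\frac{\zeta+\lambda}{\zeta-\lambda},$$
where the branch is chosen so that this expression vanishes at infinity. At $s_0$ we have $\zeta\Phi=O(\log|\lambda|)$, while the last logarithm has real part $O(1/|\lambda|)$ and imaginary part at most $4\pi$ in modulus. Hence
$$\Big|\Re\frac1{i\beta}\int_{s_0}^\infty\Phi\,\zeta'\dd s\Big|\leq\frac{4\pi}{\beta}|\Re\lambda|+O(\log|\lambda|),$$
and \eqref{logF} follows.

\smallskip
\emph{Step 3: the size of $F$ near its zeros.} If $|\lambda|$ is large and $\lambda$ is not admissible, then $\lambda'=\lambda+4R$ is admissible. Comparing the two products factor by factor, we get
$$|F(\lambda)|\leq|F(\lambda')|\prod_{n\in\mathcal S}\Big(1+\frac{C|\lambda|}{|\mu_n^2-\lambda'^2|}\Big)\leq|\lambda|^C|F(\lambda')|.$$
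The last inequality uses the lower bounds on $|\zeta(n)\pm\lambda'|$ from Step 2. Thus, on all of $\mathbb{C}$,
\begin{equation}\label{Fupper}
|F(\lambda)|\leq C(1+|\lambda|)^C\exp\Big(C_0\rho\big(|\Re\lambda|+\sqrt{|\lambda|}\big)\Big).
\end{equation}
By \eqref{mu}, $|\mu_l^2-\mu_n^2|\geq c|l-n|(l+n)$. The comparison in the other direction gives, for large $n\in\mathcal S$,
\begin{equation}\label{Flower}
|F(\mu_n+4R)|\leq C|F'(\mu_n)|\prod_{l\in\mathcal S,\ l\neq n}\Big(1+\frac{Cn}{|l-n|(l+n)}\Big)\leq n^C|F'(\mu_n)| .
\end{equation}
For large $n$, the point $\mu_n+4R$ is admissible. So is $\bar\mu_n$, because $\Re z_1<0$. All points of $\Lambda$ of large modulus are admissible as well.

\smallskip
\emph{Step 4: the multiplier.} For $a>0$, define
$$h(z)=\frac{1}{1-e^{-1}}\int_0^1e^{(z-1)t}\dd t=\frac{1-e^{z-1}}{(1-e^{-1})(1-z)},\qquad M(\lambda)=\prod_{l\geq1}h\Big(\frac{a\lambda}{l^2}\Big).$$
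We have $h(0)=1$ and $|h(z)|\leq e^{\max(\Re z,0)}$. The last bound improves by a factor $1/3$ when $|z|\geq10$. Also, $|h(z)|\geq(1+|z|)^{-1}$ when $\Re z\leq0$. Hence $M$ is entire, and
\begin{equation}\label{M}
\begin{aligned}
|M(\lambda)|&\leq3\,e^{2a\max(\Re\lambda,0)-\sqrt{a|\lambda|/10}}&&\text{for all }\lambda,\\
|M(\lambda)|&\geq\prod_{l\geq1}\big(1+a|\lambda|/l^2\big)^{-1}\geq e^{-\pi\sqrt{a|\lambda|}}&&\text{if }\Re\lambda\leq0 .
\end{aligned}
\end{equation}
Set $b=2C_0\rho$ and
$$G(\lambda)=e^{b\lambda}M(\lambda)F(\lambda)\overline{F(\bar\lambda)} .$$
The zeros of $G$ with $\Re\lambda\leq0$ are the $\mu_n$ and $\bar\mu_n$ with $n\in\mathcal S$. They are simple and lie outside $\Lambda$. By \eqref{logF}, \eqref{Flower} and \eqref{M}, for large $n\in\mathcal S$,
$$|G'(\mu_n)|\geq n^{-C}e^{-C_1(b+\sqrt a)\sqrt n},$$
where $C_1$ does not depend on $a$.

Choose first $a$, and then $\rho$, so small that
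$$2a+2b\leq\tau,\qquad b<\sqrt{a/10},\qquad C_1(b+\sqrt a)<\tau .$$
Then (b) holds, and (a) follows from \eqref{Fupper} and \eqref{M}. For large $\lambda\in\Lambda$, \eqref{logF} and \eqref{M} give $|G(\lambda)|\geq e^{-2b|\lambda|-C\sqrt{|\lambda|}}$. Since $2b<\tau$ and $G$ has no zero in $\Lambda$, this proves (c).
\end{proof}

\end{document}
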